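\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Meas}{\operatorname{Meas}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\avg}{avg}

\title{KAM tori for the nonlinear wave equation on arbitrary surfaces and planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract}: {\it We construct two-dimensional KAM tori for the nonlinear wave equation with two external parameters, on every bounded Lipschitz planar domain and every closed surface. Weyl's law with remainder is the only information used about the eigenvalues. A sum rule and a count of pairs of resonances replace the usual separation of small divisors.}

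\section{Introduction and main results}

KAM theory for the nonlinear wave equation (NLW) began with the vibrating string, in the work of Kuksin \cite{K} and Wayne \cite{W}. P\"oschel \cite{P} treated a constant potential. Cong, Gao and Liu \cite{CGL} showed that the tori of
$$u_{tt}=u_{xx}-(m+M_\xi)u+\eps u^3,\qquad u(t,0)=u(t,\pi)=0,$$
where $M_\xi$ is a Fourier multiplier, are stable for polynomially long times. In higher dimension, quasi-periodic solutions are known on tori (Bourgain \cite{B}, Berti and Bolle \cite{BB1,BB3}) and on spheres (Gr\'ebert and Paturel \cite{GP}). For forced equations they are also known on compact Lie groups and homogeneous manifolds (Berti, Corsi and Procesi \cite{BCP}). Each of these proofs uses an explicit description of the spectrum to separate the small divisors.

Can the string be replaced by a drum of arbitrary shape? Here even the existence of the tori is in question. The authors of \cite{BCP} describe the search for quasi-periodic solutions on a general compact manifold as a very hard problem, and they leave open whether such solutions exist. On general manifolds, Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} proved that small solutions exist for long but finite times.

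We give a positive answer for two frequencies in two space dimensions. Throughout, $M$ is either a bounded Lipschitz domain of $\R^2$, with Dirichlet boundary conditions, or a smooth closed Riemannian surface. The constant $m$ is such that $-\Delta+m>0$.

\begin{thm}\label{T1}
Let $\Phi_1,\Phi_2$ be any two real orthonormal eigenfunctions of $-\Delta$, with eigenvalues $\mu_1,\mu_2$. Let $M_\xi\Phi_j=\xi_j\Phi_j$ for $j=1,2$, and let $M_\xi=0$ on $\{\Phi_1,\Phi_2\}^\perp$. Consider
\begin{equation}\label{nlw}
u_{tt}=\Delta u-(m+M_\xi)u+\eps u^3\qquad\text{on }M.
\end{equation}
Fix $I_1,I_2>0$ and put $\lambda_j=\sqrt{\mu_j+m+\xi_j}$. There is $c>0$ such that, for all small $\eps>0$, the following holds for every $\xi$ in a subset of $[1,2]^2$ of measure at least $1-\eps^c$. There are a Diophantine vector $\omega\in\R^2$ and a function $U\in C^\infty(\T^2;\dom\Delta)$ such that $u(t)=U(\varphi+\omega t)$ solves \eqref{nlw} for every $\varphi\in\T^2$, and
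$$|\omega-\lambda|+\sup_\varphi\Big\|U(\varphi)-\sum_{j=1,2}\sqrt{2I_j/\lambda_j}\,\sin\varphi_j\,\Phi_j\Big\|_{L^\infty}\le\eps^c .$$
These solutions fill an embedded invariant $2$-torus in phase space.
\end{thm}

\begin{thm}\label{T2}
Let $f(\varphi,u)$ be real analytic near $\T^2\times\{0\}$, with values in $L^\infty(M)$. There is $c>0$ such that, for all small $\eps>0$ and every $\omega$ in a subset of $[1,2]^2$ of measure at least $1-\eps^c$, the equation
$$u_{tt}=\Delta u-mu+\eps f(\omega t,u)$$
has a solution $U(\omega t)$ with $U\in C^\infty(\T^2;\dom\Delta)$ and $\|U\|_{L^\infty}\le\eps^c$.
\end{thm}

\begin{rem}
No genericity, simplicity or non-resonance condition is imposed on $M$ or $m$. The proof of Theorem \ref{T1} applies equally to any entire nonlinearity. The theorems concern existence only: we do not prove that these tori are stable. We also do not treat three or more frequencies, or remove the two parameters from \eqref{nlw}.
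\end{rem}

The difficulty is the following. The eigenvalues of $-\Delta$ have mean spacing of order one. Hence a positive proportion of the sites $k\in\Z^2$ may have $(\omega\cdot k)^2$ within $\eps$ of the spectrum, and nothing is known about their arrangement. We use three observations instead of separation.

(1) A bounded operator cannot couple one eigenfunction strongly to many others. So, on average in $\omega$, only a proportion of about $1/R$ of the bonds $(k,k+e)$ at height $|\omega\cdot k|\sim R$ are resonant. This bound is critical: it still allows a chain of resonant bonds across a whole box, in each dyadic range of heights.

(2) Where these bonds are evenly spread in height, a count of pairs shows that they rarely form long chains.

(3) Where the bonds of one direction $e$ are concentrated, the other directions behave independently of them. Such a region can be crossed along a narrow corridor parallel to $e$.

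Together these give closed curves across which the Green function decays.

The Newton scheme, and the induction on scales with a shift parameter, follow Craig and Wayne \cite{CW} and Bourgain \cite{B}. The use of sublinear counts goes back to \cite{BGS}. Eigenvalue variation along rays and the symplectic frame near an approximate torus are taken from Berti and Bolle \cite{BB1,BB2}, and the frequency counterterm from Moser \cite{Mo}. Lemma \ref{Lavg} is a form of the spectral averaging used for random operators \cite{CH}. The count of pairs is in the spirit of C\'ordoba's argument for the Kakeya problem \cite{Co}.

In \S2 we define the linearized operators and their good frequencies. In \S3 we estimate the measure of the good frequencies (Theorem \ref{T3}) and deduce an abstract KAM theorem (Theorem \ref{T4}). Theorems \ref{T1} and \ref{T2} follow in \S4. The elementary lemmas used in \S3 are proved in \S5.

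\section{Definition of good frequencies}

Let $A>0$ be a self-adjoint operator with compact resolvent on a real Hilbert space $\mathcal H$. We assume that the eigenvalues $\Omega_j$ of $A^{1/2}$ satisfy
\begin{equation}\label{weyl}
\#\{j:\ R\le\Omega_j\le R+1\}\le C(1+R)\log(2+R),\qquad R\ge0 .
\end{equation}
On the complexification of $\mathcal H\oplus\mathcal H$ put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad B=-\sqrt{-1}\,JA^{1/2},\qquad D(\theta)=B(B-\theta).$$
The operator $B$ is self-adjoint, and its eigenvalues $\beta_j$ are the numbers $\pm\Omega_i$.

We write $|\cdot|$ for the sup norm of a vector and for the measure of a subset of $\R$. Let $\Pi\subset(0,\infty)^2$ be a closed square. Let $q$ be a large absolute integer, fixed in \S3, and let $N_0$ be a large integer. Put
$$N_n=N_0^{100^n},\qquad W_n=N_nN_{n-1},\qquad s=100^{q+3},\qquad s_n=s+n .$$
Divide $\Pi$ into $N_n^{26}$ equal squares, of side $d_n$. These are the {\it cells of generation $n$}. The {\it polydisc} of such a cell is the complex polydisc with the same centre and radius $2d_n$.

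Let $\mathcal D$ be the set of $\omega\in\Pi$ which, for every $n$, are at distance at least $d_n^2$ from the boundaries of the cells of generation $n$, and which satisfy
$$|\omega\cdot k|\ge\big(N_0|k|\log^2(2|k|)\big)^{-1},\qquad 0\ne k\in\Z^2 .$$
Then $\Meas(\Pi\setminus\mathcal D)\le C/N_0$.

\begin{defn}
A sequence $V_0,\dots,V_n$ is admissible if the following hold, with a small constant $c_0=c_0(A,\Pi)\le1$.

{\rm(1)} $V_j(\varphi;\omega)=\sum_{|e|\le N_j^3}\hat V_j(e;\omega)\exp(\sqrt{-1}\,e\cdot\varphi)$ takes values in the bounded operators on $\mathcal H\oplus\mathcal H$. It is given separately on the polydiscs of some cells of generation $j$, each contained in a cell that carries $V_{j-1}$. It is holomorphic in $\omega$, and self-adjoint for real $\varphi,\omega$.

{\rm(2)} $\sum_e\|\hat V_j(e)\|\le c_0$ on each polydisc, and $\sum_e\|\partial_\omega\hat V_j(e)\|\le c_0$ within distance $d_j$ of its centre.

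{\rm(3)} $\sum_e\|\hat V_{j+1}(e)-\hat V_j(e)\|\le N_j^{-s/8}$.
\end{defn}

We identify $V_j$ with the matrix $\hat V_j(k-k')$ acting on $\ell^2(\Z^2;\mathcal H\oplus\mathcal H)$. For $\omega$ in a cell of generation $n-1$ with centre $\omega^*$, set
$$|k|_n=\max\Big\{\frac{|k_1|}{W_n},\frac{|\omega^*\cdot k|}{N_n}\Big\},\qquad
\Lambda_n=\{k\in\Z^2:|k|_n\le1\},\qquad E_n(k)=N_n^{s_n|k|_n}.$$
Given $\alpha\in[0,1]$, the {\it height} of the site $k$ is $\theta_k=\omega\cdot k+\alpha\omega_2$. On $\Lambda_n$ we have $|\theta_k-\omega^*\cdot k|\le CN_n/N_{n-1}$.

\begin{defn}
Let $L_n(\omega,\alpha)$ be the restriction of $\diag D(\theta_k)+V_{n-1}$ to $\Lambda_n$. The pair $(\omega,\alpha)$ is $n$-good if
$$\|L_n^{-1}\|\le N_n^{10}\qquad\text{and}\qquad\|E_nL_n^{-1}E_n^{-1}\|\le N_n^{10}.$$
\end{defn}

\section{The abstract results}

\begin{thm}[Measure of the good frequencies]\label{T3}
Let $N_0$ be large, let $n\ge q$, and let $V_0,\dots,V_n$ be admissible. Let $\mathcal G\subset\mathcal D$ be a measurable set covered by cells that carry $V_n$. Suppose that every $\omega\in\mathcal G$ satisfies
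\begin{equation}\label{ind}
|\{\alpha:\ (\omega,\alpha)\text{ is not $n$-good}\}|\le N_{n-1}^{-1/100}.
\end{equation}
Then, for every $\alpha\in[0,1]$,
$$\Meas\{\omega\in\mathcal G:\ (\omega,\alpha)\text{ is not $(n+1)$-good}\}\le N_n^{-1/50}.$$
\end{thm}

\begin{proof}
Put
$$K=N_n,\quad N=N_{n+1}=K^{100},\quad W=KN,\quad\rho=N_{n-q}^6,\quad\gamma=\rho^{-20}.$$
We write $X\lesssim Y$ if $X\le\rho^CY$ with an absolute exponent $C$, independent of $q$. Only finitely many such exponents occur. We fix $q$ so that all the resulting powers of $\rho$ are less than $N_{n-1}^{1/1000}$. We then take $N_0$ so large that all fixed constants, as well as $\log N$ and $s_{n+1}$, are less than $\rho^{1/100}$. In particular,
\begin{equation}\label{dio}
|\omega\cdot k|\ge\rho^{-1/2}|k|^{-1}\qquad\text{for }\omega\in\mathcal D,\ 0<|k|\le N^3 .
\end{equation}

Let $V=V_{n-q}$. It couples only sites at distance at most $\sqrt\rho$, and
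\begin{equation}\label{approx}
\|V_n-V\|+\|V_n-V_{n-1}\|\le N^{-40}.
\end{equation}
There are at most $\rho^5$ cells of generation $n-q$. It therefore suffices to prove the estimates of Steps 1 and 2 with $\omega$ integrated over one such cell.

We identify $k$ with $k+(0,\alpha)$, so that $\theta_k=\omega\cdot k$. Let $L_\Lambda$ denote the restriction of $\diag D(\theta_k)+V$ to a set $\Lambda$.

Let $R_0$ be the power of $2$ in $(K^{2/3}/2,K^{2/3}]$, and let $R$ run over the powers of $2$ in $[R_0,2N]$. Divide $[R,2R]$ into intervals of length $\ell=R/\lceil R^{1/3}\rceil$, called {\it slabs}. Note that $\ell$ is comparable to $R^{2/3}$. A site lies in a slab if its height does. We describe positive heights only. Negative heights are treated in the same way, with $-B$ in place of $B$.

\medskip\noindent{\bf Step 1. The sum rule and the bad bonds.}

Let $V_{e,a}$, $a\in\mathbb N^2$, be the Taylor coefficients of $\hat V(e;\omega)$ at the centre of the cell, with its polydisc rescaled to radius one. They have norm at most $1$. For an orthonormal eigenbasis $(f_j)$ of $B$, put
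$$c_{ij}=4\sum_{e,a}2^{-a_1-a_2}|\langle V_{e,a}f_j,f_i\rangle|^2 .$$
By Cauchy--Schwarz, $|\langle\hat V(e;\omega)f_j,f_i\rangle|^2\le c_{ij}$ within distance $d_{n-q}$ of the centre. By Parseval's identity, all row and column sums of $(c_{ij})$ are $\lesssim1$. Define
$$a_j(\theta)=\big(1+\beta_j^2(\beta_j-\theta)^2\big)^{-1/2},\qquad\psi(\theta)=\sum_ja_j(\theta)^2,$$
$$\Psi(\theta,\theta')=\sum_{i,j}c_{ij}a_i(\theta)a_j(\theta')+R^{-1}\psi(\theta)\psi(\theta').$$
These functions do not depend on $\omega$. By \eqref{beta}, they change by a factor $\lesssim1$ when their arguments move by $\lesssim1/R$ in $[R/4,4R]$.

For a unit interval $I\subset[R/4,4R]$ we have $\int_Ia_j\lesssim|\beta_j|^{-1}(1+\dist(\beta_j,I))^{-1}$. So \eqref{weyl} gives $\sum_j(\int_Ia_j)^2\lesssim1/R$. Using also $\int_\R a_j^2=\pi/|\beta_j|$ and Schur's test, we obtain for such intervals
\begin{equation}\label{sum}
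\int_I\psi\lesssim1,\qquad\iint_{I\times I'}\Psi\lesssim\frac1R .
\end{equation}

For a self-adjoint operator $X$ and $w>0$, put
$$[X]_w=(X^2+w^2)^{-1/4},\qquad\varsigma_w(X)=w\,\|[X]_w\|^2\le1 .$$
Thus $\varsigma_w(X)\ge2^{-1/2}$ exactly when $X$ has spectrum in $[-w,w]$.

Let $\Lambda,\Lambda'$ be disjoint finite sets with heights in $[R/3,3R]$, and let $1/R\le w\le1$. Let $X(\tau)$ be $L_\Lambda$ with $V$ held fixed and all heights increased by $\tau$. Define $X'(\tau')$ from $\Lambda'$ in the same way. We average over $|\tau|,|\tau'|\le1/R$, bound operator norms by Hilbert--Schmidt norms, and apply Lemma \ref{Lavg}. This gives
\begin{equation}\label{avg}
\begin{split}
\avg\big\|[X(\tau)]_wV[X'(\tau')]_w\big\|^2&\lesssim\sum_{k\in\Lambda,\ k'\in\Lambda',\ |k-k'|\le\rho}\Psi(\theta_k,\theta_{k'}),\\
\avg\varsigma_w(X(\tau))^2&\lesssim w\sum_{k\in\Lambda}\psi(\theta_k).
\end{split}
\end{equation}
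Lemma \ref{Lcomp} and \eqref{beta} also give a stability property:

\smallskip\noindent{\bf(S)} If the heights move by $O(w/R)$ and $V$ moves by $O(\rho^{-10}w)$, then each of $\|[X]_wV[X']_w\|$ and $\varsigma_w(X)$ becomes at most $C$ times its old value, plus $C\rho^{-10}$.
\smallskip

Now take single sites. Put $X_\theta=D(\theta)+\hat V(0)$, and omit the subscript $w$ when $w=|\theta|^{-1/2}$. For $0<|e|\le\rho$ define
$$\kappa_e(\theta,\theta')=\big\|[X_\theta]\hat V(-e)[X_{\theta'}]\big\|+\varsigma(X_\theta)\varsigma(X_{\theta'}).$$
A height $\theta$, or a site of that height, is called
\begin{itemize}
\item {\it singular} if $\varsigma(X_\theta)\ge2^{-1/2}$;
\item {\it $e$-bad} if $\kappa_e(\theta,\theta+\omega\cdot e)\ge\rho^{-3}$;
\item {\it irregular} if it is singular, or $e$-bad for some $e$.
\end{itemize}
If $k$ and $k+e$ are both singular, then $k$ is $e$-bad.

Fix $e$ and a slab $\Sigma$. Choose a basis $e_0,e_1$ of $\Z^2$ with $e\in\Z e_0$ and $|e_0|,|e_1|\le\rho$. We use the coordinates
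$$p_0=\omega\cdot e_0,\qquad p_1=\omega\cdot e_1,\qquad k=\mu e_0+\nu e_1,\qquad\theta_k=\mu p_0+\nu p_1 .$$
Treating the two half planes separately, we may assume $p_0>0$. On $\mathcal D$ we have $\rho^{-3/2}\le p_0\le C\rho$.

We use two grids in the $(p_0,p_1)$ plane. The first consists of rectangles $Q$ of size $\gamma R^{-3/2}\times\gamma R^{-1/2}$. The second consists of squares $Q^*$ of side $\gamma/R$. All these lengths are rounded down to powers of $2$, and the grids are dyadic.

Let $S_Q^0$ be the set of $\theta$ within distance $\ell$ of $\Sigma$ that are $e$-bad for some $\omega\in Q$. Let $S_Q$ be its $R^{-3/2}$-neighbourhood. Put
$$\mathfrak m(\omega)=|S_Q|\quad(\omega\in Q),\qquad F_e(\omega)=\int_{\dist(\theta,\Sigma)\le2\ell}\Psi(\theta,\theta+\omega\cdot e)\,d\theta .$$
The function $F_e$ depends only on $\omega\cdot e$. So \eqref{sum} gives
\begin{equation}\label{FF}
\int F_e\,d\omega\lesssim\ell/R,\qquad\int F_eF_{e'}\,d\omega\lesssim(\ell/R)^2\quad\text{if $e'$ is not parallel to $e$}.
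\end{equation}

Freeze $V$ at one point of $Q^*$. By (S), for $\omega\in Q^*\cap Q$ and $\theta\in S_Q$, the frozen quantity $\kappa_e(\theta,\theta+\omega\cdot e)$ is at least $\rho^{-4}$. As $\theta$ and $p_0$ vary, its two arguments vary independently, within a strip of width at most $1/R$. Cover this strip by squares of side $1/R$ and use \eqref{avg} on each. We obtain
\begin{equation}\label{first}
\int_{Q^*}\mathfrak m\lesssim\int_{Q^*}F_e,\qquad\text{and hence}\qquad\int\mathfrak m\,d\omega\lesssim\ell/R .
\end{equation}

Call $\Sigma$ {\it $e$-heavy} at $\omega$ if $\mathfrak m(\omega)>R^{-1/4}$. Call it {\it heavy} if it is $e$-heavy for some $e$, and {\it light} otherwise. For each heavy slab select one such $e$, say the first in a fixed ordering. By \eqref{first}, the number $n_0$ of heavy slabs in $[R,2R]$ satisfies
\begin{equation}\label{n0}
\int n_0\,d\omega\lesssim R^{1/4}.
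\end{equation}

\medskip\noindent{\bf Step 2. Count the obstacles.}

We define three kinds of {\it obstacles} among the sites with $N/\rho\le|k|\le\rho W$. All sites counted in this step satisfy $N/\rho^2\le|k|\le\rho^2W$. By \eqref{dio}, their heights are separated by $\gtrsim1/W$ when $\omega\in\mathcal D$. So Lemma \ref{Lcount} applies to them, with $L\lesssim W$, on every segment of frequencies that meets $\mathcal D$.

\smallskip\noindent{\bf Case 1.} A site $z$ in a light slab $\Sigma$ is an obstacle of the first kind if, for some $e$, at least $\ell\rho^{-5}$ sites within distance $\ell/\rho$ of $z$ are $e$-bad. Let $n_1$ be the least number of balls of radius $\ell$ that cover these obstacles with heights in $[R,2R]$.

Fix $\Sigma$ and $e$. Let $\mathcal P(\omega)$ count the pairs $(k,k+d)$ of $e$-bad sites, with heights within $\ell$ of $\Sigma$ and $|d|\le\ell$, for which
$$d\notin\Z e_0\qquad\text{or}\qquad|d|\ge\ell\rho^{-6}.$$
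An obstacle associated with $e$ has $\gtrsim\ell^2$ such pairs within distance $\ell/\rho$. Taking a maximal $3\ell/\rho$-separated family of obstacles in each slab, we get
\begin{equation}\label{cover}
n_1\lesssim\ell^{-2}\sum_{\Sigma\text{ light}}\ \sum_e\mathcal P .
\end{equation}
Fix a rectangle $Q$ that meets $\mathcal D$. Write $S=S_Q$ and $\mathfrak m=|S|$. We estimate $(\Meas Q)^{-1}\int_{Q\cap\mathcal D}\mathcal P$ in three parts.

(a) {\it Pairs with $d\notin\Z e_0$.} Fix $d$. Each $k$ has $|\mu|\gtrsim N$ or $|\nu|\gtrsim N$. Accordingly, cut $Q$ into segments of length comparable to $\gamma R^{-3/2}/\ell$, in the direction $p_0$ or $p_1$. On such a segment $\omega\cdot d$ varies by at most $R^{-3/2}$. So every counted pair has $\theta_k\in S\cap(S-\omega'\cdot d)$, where $\omega'$ is any fixed point of the segment. Apply Lemma \ref{Lcount} with $h\gtrsim NR^{-3/2}/\ell\gtrsim R^{-7/6}$, and average in $\omega'$. The contribution is
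$$\lesssim(W+R^{7/6})\sum_d\avg_Q|S\cap(S-\omega\cdot d)| .$$
The numbers $\omega\cdot d$, $|d|\le\ell$, are separated by $\gtrsim1/\ell$ at a point of $Q\cap\mathcal D$. This persists when $p_0$ varies in $Q$, because $\ell R^{-3/2}$ is smaller than $1/\ell$ by a factor comparable to $R^{1/6}$. We can therefore apply Lemma \ref{Lcount} again, now in the variable $d$, on each full $p_1$-segment of $Q$. Here $h\gtrsim R^{-1/2}$ and $T=S-\theta$, with $\theta\in S$. The sum over $d$ is thus $\lesssim(\ell+R^{1/2})\mathfrak m^2$. The total is $\lesssim WR^{5/6}\mathfrak m^2$.

(b) {\it Pairs with $d\in\Z e_0$ and $|\nu(k)|\ge1$.} Now $\omega\cdot d$ is constant on the full $p_1$-segments of $Q$. Counting $k$ on them gives a factor $W+R^{1/2}$. Counting $d$ on the full $p_0$-segments, with $L\lesssim1$ and $h\gtrsim\ell R^{-3/2}$, gives $(1+R^{3/2}/\ell)\mathfrak m^2$. The total is again $\lesssim WR^{5/6}\mathfrak m^2$.

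(c) {\it Pairs with $d\in\Z e_0$ and $|\nu(k)|<1$.} These $k$ lie on at most two lines, and $|\mu|\gtrsim N$. Count the $e$-bad sites of each line on the full $p_0$-segments, with $L\lesssim1$, and multiply by the number of choices of $d$. This gives $\lesssim\ell(1+R^{3/2}/N)\mathfrak m\lesssim R^{7/6}\mathfrak m$.

If $\mathfrak m\le R^{-1/4}$, the three contributions add up to $\lesssim WR^{7/12}\mathfrak m$. By \eqref{first} and \eqref{cover},
\begin{equation}\label{n1}
\int_{\mathcal D}\ell n_1\,d\omega\lesssim WR^{7/12}/\ell\lesssim WR^{-1/12}.
\end{equation}

\smallskip\noindent{\bf Case 2.} Let $\Sigma=[\theta^*,\theta^*+\ell]$ and fix $e$. A {\it foot} is a site $k$ with $|k_1|\ge W/\rho$ and $\theta^*\le\theta_k<\theta^*+p_0$. Its {\it corridor} is the union of the segments
$$\Lambda^\nu=\{k+\mu e_0+\nu e_1:\ \mu\in\Z,\ 0\le\mu\le\ell/p_0\},\qquad\nu\in\Z,\ |\nu|\le\rho^3 .$$
Put $X_\nu=L_{\Lambda^\nu}$ and $w=1/R$. Thus all bonds parallel to $e$ are included in the operators $X_\nu$. The corridor is {\it closed} if, for some $\nu\ne\nu'$,
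$$\big\|[X_\nu]_wV[X_{\nu'}]_w\big\|+\varsigma_w(X_\nu)\ge\rho^{-3}.$$
The obstacles of the second kind are the feet of closed corridors in heavy slabs, for the selected $e$. Let $n_2$ be their number, for the slabs in $[R,2R]$.

Fix a full $p_1$-segment of a square $Q^*$, and assume that it meets $\mathcal D$. Cut it into pieces of length comparable to $\gamma R^{-2}$. For each piece, let $T\subset[\theta^*,\theta^*+p_0)$ be the set of heights of a foot for which the corridor is closed at some frequency in the piece.

By (S) we may freeze $V$ on the whole segment, lowering the threshold to $\rho^{-4}$. Since $p_0$ is fixed, $X_\nu$ then depends only on $\theta+\nu p_1$, where $\theta$ is the height of the foot. For $\nu\ne\nu'$, the numbers $\theta+\nu p_1$ and $\theta+\nu'p_1$ vary independently. As in the proof of \eqref{first}, estimate \eqref{avg} gives
$$\avg_{p_1}|T|\lesssim F':=\ell/R+\sum_{|e'|\le\rho,\ e'\notin\Z e_0}F_{e'} .$$
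Here the sum over the sites of $\Lambda^\nu$ and the integral over $\theta\in[\theta^*,\theta^*+p_0)$ have combined into one integral over the slab.

The $\nu$-coordinate of a foot satisfies $\omega_2|\nu(k)|=|k_1p_0-e_{0,1}\theta_k|\gtrsim W$, where $e_{0,1}$ is the first component of $e_0$. This is where we use $W=KN$. Lemma \ref{Lcount} therefore applies on each piece that meets $\mathcal D$, with $h\gtrsim WR^{-2}\gtrsim1/W$. So the number of closed corridors, multiplied by $1_{\mathcal D}$, has average $\lesssim WF'$ on the segment.

The function $\mathfrak m$ is constant on this segment. The indicator of being $e$-heavy is at most $R^{1/4}\mathfrak m$. Moreover, $F'$ varies by a factor $\lesssim1$ on $Q^*$. Hence \eqref{first} and \eqref{FF} give
\begin{equation}\label{n2}
\int_{\mathcal D}n_2\,d\omega\lesssim WR^{1/4}\sum_{\Sigma,e}\int F_eF'\,d\omega\lesssim WR^{1/4}\,\ell/R\lesssim WR^{-1/12}.
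\end{equation}

\smallskip\noindent{\bf Case 3.} A site is an obstacle of the third kind if its height is within $\rho^2$ of an endpoint of a slab, and some irregular site lies within distance $\rho^5$ of it. Let $n_3$ be their number, for the slabs in $[R,2R]$.

Cut the cell into squares of side comparable to $\gamma R^{-3/2}$. For each square, let $T$ be the set of heights in a given unit interval that are irregular for some frequency in the square. By (S), \eqref{avg} and \eqref{sum} we have $\int|T|\,d\omega\lesssim R^{-1/2}$. Indeed, singular heights contribute $R^{-1/2}$ and bad heights contribute $R^{-1}$. Apply Lemma \ref{Lcount} on segments parallel to the axes, with $h\gtrsim NR^{-3/2}$. Only $\lesssim R^{1/3}$ unit intervals are involved, so
\begin{equation}\label{n3}
\int_{\mathcal D}n_3\,d\omega\lesssim WR^{-1/6}.
\end{equation}

We now use \eqref{n0}, \eqref{n1}--\eqref{n3}, Markov's inequality and Lemma \ref{Lweg}. After removing from $\mathcal G$ a set of measure at most $K^{-1/50}$, we have for all $R$
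\begin{equation}\label{all}
n_0\le K^{1/40}R^{1/4},\qquad\ell n_1+n_2+n_3\le K^{1/40}WR^{-1/12},\qquad\|L_{n+1}^{-1}\|\le N^7 .
\end{equation}
Fix a remaining $\omega$. We show that $(\omega,\alpha)$ is $(n+1)$-good.

\medskip\noindent{\bf Step 3. Choose a closed curve that avoids the obstacles.}

Let $\Gamma(\theta)$ be continuous, with $\Gamma(0)=0$, with slope $e_{0,1}/p_0$ on each heavy slab (for the selected $e$), and with slope zero elsewhere. Put
$$Y(k)=k_1-\Gamma(\theta_k).$$
In a heavy slab, $Y$ is constant in the direction $e_0$. Its Lipschitz constant is at most $C\rho^{5/2}$. By \eqref{all}, $|\Gamma|\lesssim K^{1/40}N^{11/12}$, so $|\Gamma|\le N$.

Let $\delta=1/s_{n+1}$ and fix an integer $1\le j<s_{n+1}$. Let $I$ be the middle third of $[j\delta,(j+1)\delta]$.

For an integer $a$, let $k(a)$ be the site with first coordinate $a$ and height $\alpha(a)\omega_2\in[0,\omega_2)$. Call $a$ {\it free} if
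\begin{itemize}
\item no obstacle $z$ has $|Y(z)-a|\le\rho^4$, and
\item $(\omega,\alpha')$ is $n$-good for some $\alpha'$ with $|\alpha'-\alpha(a)|\le1/W$.
\end{itemize}
By \eqref{all}, the first condition excludes $\lesssim WK^{1/40-1/18}$ integers. By \eqref{dio}, the numbers $\alpha(a)$, $|a|\le W$, are $(\rho W)^{-1}$-separated. So by \eqref{ind}, the second condition excludes at most $2\rho WN_{n-1}^{-1/100}$ of them. Hence there are free integers $a_+\in WI$ and $a_-\in-WI$.

The interval $NI$ contains $\gtrsim N^{1/3}$ slabs. By \eqref{all}, the number of them that are heavy, or contain an obstacle of the first kind, is $\lesssim K^{41/40}N^{1/4}\le N^{0.27}$. Let $b_+$ be the midpoint of one of the other slabs. Choose $b_-\in-NI$ likewise. Put
$$\mathcal U_0=\{k:\ a_-\le Y(k)\le a_+,\ \ b_-\le\theta_k\le b_+\}.$$
Let $\partial$ be the set of sites within distance $\sqrt\rho$ of both $\mathcal U_0$ and its complement. Each $z\in\partial$ satisfies $|Y(z)-a_\pm|\le C\rho^3$ or $|\theta_z-b_\pm|\le C\sqrt\rho$. The $N^{0.9}$-neighbourhood of $\partial$ lies in the ring $\{j\delta\le|k|_{n+1}<(j+1)\delta\}$. All local arguments below take place in this neighbourhood.

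\medskip\noindent{\bf Step 4. Show decay across the curve.}

Let $L_{n+1}h=f$, where $f$ is supported in $\{|k|_{n+1}<j\delta\}$. Let $H_j$ be the norm of $h$ on $\{|k|_{n+1}\ge j\delta\}$. We claim that
\begin{equation}\label{drop}
H_{j+1}\le N^{-20}H_j .
\end{equation}
By homogeneity, it suffices to show that $H_j\le1$ implies $H_{j+1}\le N^{-20}$. We first find sites where $h$ is small, by restricting the equation to suitable subsets.

(a) {\it If $|\theta_z|\ge R_0/2$ and no irregular site lies within $\rho/3$ of $z$, then $\|h_z\|\le N^{-35}$.}

Lemma \ref{Ldec} applies to the ball of radius $\rho/3$, with single sites as blocks and range $\sqrt\rho$. Together with \eqref{approx}, it gives $\|h_z\|\lesssim N^{1/2}(\exp(-\sqrt\rho/4)+N^{-40})$.

(b) {\it If $z\in\partial$ lies in a heavy slab, then $\|h_z\|\le N^{-30}$.}

Here $|Y(z)-a_\pm|\le C\rho^3$. Take the corridor whose axis $\Lambda^0$ contains $z$. Since $a_\pm$ is free, the corridor is not closed, and no irregular site lies within $\rho^5$ of either end of its axis. Lemma \ref{Ldec} applies, with the segments $\Lambda^\nu$ as blocks and range $\rho^2$ in $\nu$. An outside site coupled to the corridor by $V$ either has $|\nu|>\rho^3$, or lies within $C\rho^4$ of an end of the axis. In the second case (a) applies to it. Hence $\|h_z\|\lesssim N(\exp(-\rho/2)+N^{-35})$.

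(c) {\it If $z\in\partial$ and $|\theta_z|<R_0$, then $\|h_z\|\le N^{-30}$.}

Here $|z-k(a_\pm)|\le CK^{2/3}$, so $|z-k(a_\pm)|_n\le1/4$. On $k(a_\pm)+\Lambda_n$ the operator is $L_n(\omega,\alpha(a_\pm))$, up to the error in \eqref{approx}. The boundary terms of $V_{n-1}$ are supported in $|k-k(a_\pm)|_n\ge3/4$. Since $a_\pm$ is free, Lemma \ref{Lpert} with the weight $E_n^{-1}$ gives $\|h_z\|\le CK^{10}(K^{-s/2}+N^{-40})$.

Let $\mathcal Z=\{k:\|h_k\|>N^{-30}\}$. Divide it into clusters by joining sites at distance at most $2\sqrt\rho$. By (b), (c) and Step 3, every $z\in\mathcal Z\cap\partial$ lies in a light slab and is not an obstacle of the first kind.

The cluster of such a $z$ stays within distance $\ell/(2\rho)$ of it. Otherwise (a) would yield a chain of at least $\ell/(3\rho^2)$ distinct irregular sites within $\ell/\rho$ of $z$, with steps at most $\rho$. Of two consecutive sites in this chain, at least one is $e$-bad for some $e$. There are at most $5\rho^2$ vectors $e$, so $z$ would be an obstacle of the first kind.

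Let $\mathcal Z'$ be the union of the clusters that meet $\partial$. Let $\mathcal U$ be the union of $\mathcal U_0$ and the $\sqrt\rho$-neighbourhood of $\mathcal Z'$. Suppose that $k\in\mathcal U$, $k'\notin\mathcal U$ and $|k-k'|\le\sqrt\rho$. If $k$ or $k'$ were in $\mathcal Z$, it would be in $\mathcal Z'$, and this would force $k'\in\mathcal U$. So neither is in $\mathcal Z$. Therefore
$$L_{n+1}(1_{\mathcal U^c}h)=(V_n1_{\mathcal U^c}-1_{\mathcal U^c}V_n)h$$
has norm at most $N^{-27}$. Here we used \eqref{approx} and the fact that $V_n$ has range $K^3$. Now \eqref{drop} follows from the last bound in \eqref{all}.

Finally, split $\Lambda_{n+1}$ into the $s_{n+1}+1$ rings $\{j\delta\le|k|_{n+1}<(j+1)\delta\}$. By \eqref{drop}, the block of $L_{n+1}^{-1}$ from ring $i$ to ring $j$ has norm at most $N^{7-20\max(j-i-1,0)}$. Conjugation by $E_{n+1}$ multiplies this by at most $N^{j-i+1}$. Hence
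$$\|E_{n+1}L_{n+1}^{-1}E_{n+1}^{-1}\|\le(s_{n+1}+1)^2N^9\le N^{10}.\qedhere$$
\end{proof}

We now consider the Hamiltonian
$$H=\lambda\cdot y+\tfrac12\big(\|v\|^2+\langle Au,u\rangle\big)+\eps P(x,y,u;\lambda),\qquad(x,y)\in\T^2\times\R^2,$$
with equations $\dot x=H_y$, $\dot y=-H_x$, $\dot u=H_v$, $\dot v=-H_u$. We assume that $P$ is real for real arguments, and that it is holomorphic and bounded on
$$|\operatorname{Im}x|<\sigma,\qquad|y|<\sigma,\qquad\|Au\|<\sigma,\qquad\dist(\lambda,\Pi)<\sigma$$
for some $\sigma>0$. We assume the same of its gradient, with values in $\C^4\times\mathcal H$, and of its Hessian, with values in the bounded operators on $\C^4\times\mathcal H$.

\begin{thm}[Existence of KAM tori]\label{T4}
Assume \eqref{weyl}. There is $c>0$ such that, for all small $\eps>0$, there are a set $\mathcal G\subset\Pi$ of Diophantine vectors, with $\Meas(\Pi\setminus\mathcal G)\le\eps^c$, and a map $\lambda:\mathcal G\to\R^2$ with the following properties.

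{\rm(1)} The sup norm and the Lipschitz constant of $\lambda(\omega)-\omega$ are at most $\eps^c$.

{\rm(2)} For $\omega\in\mathcal G$, the Hamiltonian with $\lambda=\lambda(\omega)$ has an invariant torus with frequency $\omega$. Its embedding into $\T^2\times\R^2\times\dom A\times\dom A^{1/2}$ is $C^\infty$, and is $\eps^c$-close in $C^1$ to $\varphi\mapsto(\varphi,0,0,0)$.
\end{thm}

\begin{proof}
Write $z=(u,v)$, $\partial=\partial_\varphi$, and use a dot for $\omega\cdot\partial$. Put $\mathcal J(x,y,z)=(y,-x,Jz)$. We look for $\iota=(\varphi+X,Y,Z)$ and $\lambda$ such that
$$F(\iota,\lambda):=\mathcal J\dot\iota+\nabla H(\iota;\lambda)=0 .$$
The unknowns $(X,Y,Z)$ take values in $\C^4\times\dom A\times\dom A^{1/2}$, and $F$ takes values in $\C^4\times\mathcal H\times\dom A^{1/2}$. Transposes refer to the bilinear pairing given by $\mathcal H$.

For a function on $\T^2$ and a weight $E$, put $\|f\|_E=\sum_kE(k)\|f_k\|$. Write $\|f\|_n$ for the weight $(1+|k|)\exp(|k|/N_n^2)$. All our weights are submultiplicative. So, by Taylor expansion, the derivatives of $P$ define bounded holomorphic maps on a fixed ball in each of these norms. With $K=N_n$ and $N=N_{n+1}$ we have
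\begin{equation}\label{weights}
E_{n+1}(k)\le\exp\Big(\frac{|k|}{2K^2}\Big),\qquad(1+|k|)\exp\Big(\frac{|k|}{N^2}\Big)\le N^3E_{n+1}(k)^{1/4}.
\end{equation}

\medskip\noindent{\bf Step 1. Set up the induction.}

Let $N_0=\lfloor\eps^{-1/(100^qs_q)}\rfloor$ and $r_n=N_n^{-s_n/2}$. For $n\le q$ put $\iota_n=(\varphi,0,0)$ and $\lambda_n=\omega$ on all cells. We construct sets $\mathcal D\supset\mathcal G_q\supset\mathcal G_{q+1}\supset\cdots$. For $n\ge q$, on the polydisc of each cell of generation $n$ that meets $\mathcal G_n$, we require holomorphic $\iota_n,\lambda_n$, real for real $\omega$, with
\begin{equation}\label{NM}
\|\iota_n-\iota_{n-1}\|_n+|\lambda_n-\lambda_{n-1}|\le r_{n-1}^{1/2},\qquad\|F(\iota_n,\lambda_n)\|_n\le r_n .
\end{equation}
This holds for $n=q$, since $C\eps\le r_q$.

Given $\iota=\iota_n$ and $\lambda=\lambda_n$, put $a=1+\partial X$ and
$$\mathcal N(\eta,w)=\big(0,\ (a^T)^{-1}(\eta-\partial Z^TJw),\ w\big),\qquad
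\mathcal M(\zeta,\eta,w)=\partial\iota\,\zeta+\mathcal N(\eta,w).$$
The map $\mathcal M$ is triangular and invertible. Let
$$\mathcal S=\eps\,\mathcal N^T\nabla^2P(\iota)\,\mathcal N,\qquad T=\diag(1,A^{1/2}).$$
Since $\partial u\in\dom A$, the operator $T\mathcal S_{ww}T$ is bounded on $\mathcal H\oplus\mathcal H$, with size $O(\eps)$. Let $V_n$ be its Fourier truncation to $|e|\le N_n^3$. The truncation error is at most $\exp(-N_n/2)$ in the weight $E_{n+1}$. By \eqref{NM} and Cauchy's estimate, $V_0,\dots,V_n$ is admissible.

Let $\mathcal G_{q-1}=\mathcal D$. Let $\mathcal G_n$ consist of those $\omega\in\mathcal G_{n-1}$ for which $(\omega,0)$ is $n$-good and \eqref{ind} holds. For each $\alpha$, the set of $\omega\in\mathcal G_{n-1}$ for which $(\omega,\alpha)$ is not $n$-good has measure at most $N_{n-1}^{-1/50}$. For $n>q$ this is Theorem \ref{T3}. For $n=q$ it follows from Lemma \ref{Lweg} for the diagonal operator, by a Neumann series in $\eps$. By Fubini's theorem and Markov's inequality,
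\begin{equation}\label{meas}
\Meas(\mathcal G_{n-1}\setminus\mathcal G_n)\le2N_{n-1}^{-1/100}.
\end{equation}
From now on we work on the polydisc of a cell of generation $n+1$ that meets $\mathcal G_{n+1}$. We write $E=E_{n+1}$ and $\Lambda=\Lambda_{n+1}$.

\medskip\noindent{\bf Step 2. Reduce the linearized equation to triangular form.}

Let $\mathcal L=d_\iota F$ and $\Xi=\partial\iota^T\mathcal J\partial\iota$. Then
$$\mathcal L\,\partial\iota=\partial F,\qquad\dot\Xi=\partial\iota^T\partial F-\partial F^T\partial\iota .$$
The mean of $\Xi$ vanishes, because the symplectic form is exact. Divide by $\omega\cdot k$ for $0\ne k\in\Lambda$, where $|\omega\cdot k|\ge N^{-2}$, and use the exponential decay of $\partial\iota$ outside $\Lambda$. This gives $\|\Xi\|_E\le CN^2r_n$.

By construction $\partial\iota^T\mathcal J\mathcal N(\eta,w)=\eta$. Therefore
$$\mathcal L(\partial\iota\,\zeta)=\mathcal J\partial\iota\,\dot\zeta+\partial F\,\zeta,\qquad
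\partial\iota^T\mathcal L\,\mathcal N(\eta,w)=\dot\eta+\partial F^T\mathcal N(\eta,w).$$
Also $\mathcal N^T\mathcal J\dot{\mathcal N}=0$, since $\dot{\mathcal N}$ has only a $y$-component and $\mathcal N$ has no $x$-component. It follows that, on functions with Fourier support in $\Lambda$, the operator $\mathcal M^T\mathcal L\mathcal M$ differs by at most $N^4r_n$, in the weight $E$, from
$$\mathcal T(\zeta,\eta,w)=\big(\dot\eta,\ \ -\dot\zeta+\mathcal S_{\eta\eta}\eta+\mathcal S_{\eta w}w,\ \ \mathcal L^\perp w+\mathcal S_{w\eta}\eta\big).$$
Here $\mathcal L^\perp w=J\dot w+\diag(A,1)w+T^{-1}V_nT^{-1}w$, so that
$$T\mathcal L^\perp T=\diag D(\omega\cdot k)+V_n .$$
By Lemma \ref{Lpert}, the restriction of $\mathcal L^\perp$ to $\Lambda$ has an inverse of norm at most $N^{14}$. This holds both in the weight $E$ and in the weight $1$.

Put $b=(b_\zeta,b_\eta,b_w)=\mathcal M^T\partial_\lambda F$. The component $b_\zeta=\partial[(\partial_\lambda H)\circ\iota]$ has mean zero. Let $\mathsf P$ truncate to $\Lambda$ and remove the mean of the first component. For $g$ in the range of $\mathsf P$, we solve
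\begin{equation}\label{lin}
\mathsf P\big(\mathcal T(\zeta,\eta,w)+b\hat\lambda\big)=g
\end{equation}
with Fourier support in $\Lambda$, and with $\zeta,\eta$ of mean zero.

The first and third equations give $\eta$ and $w$ as affine functions of $\hat\lambda$. Denote their linear parts by $\eta^{n+1},w^{n+1}$. These have norm at most $N^{17}$ in the weight $E$. The mean of the second equation is then a linear system for $\hat\lambda$, whose matrix $\mathcal Q_{n+1}$ is the mean of
$$b_\eta+\mathcal S_{\eta\eta}\eta^{n+1}+\mathcal S_{\eta w}w^{n+1}.$$

This matrix is close to the identity. First, $\mathcal Q_q=1+O(\eps N_q^{17})$. Next, $(\eta^n,w^n)$ is bounded by $K^{17}$ in the weight $E_n$. So it solves the equations for $(\eta^{n+1},w^{n+1})$ up to an error $CK^{17}(K^{-s}+N_{n-1}^{-s/8})$ in the weight $1$. Inverting in that weight gives $\|\mathcal Q_{n+1}-\mathcal Q_n\|\le1/K$. Hence $\|\mathcal Q_{n+1}-1\|\le1/2$.

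This determines $\hat\lambda$, and the second equation then determines $\zeta$. So \eqref{lin} has a solution, linear in $g$, for which $h=\mathcal M(\zeta,\eta,w)$ satisfies
$$\|h\|_E+|\hat\lambda|\le N^{40}\|g\|_E .$$

\medskip\noindent{\bf Step 3. Construct the correction.}

By Step 2 and Taylor's formula,
$$\mathsf P\mathcal M^TF(\iota+h,\lambda+\hat\lambda)=\mathsf P\mathcal M^TF(\iota,\lambda)+g+\mathcal R(g).$$
Here $\mathcal R(0)=0$, and $\mathcal R$ has Lipschitz constant at most $N^{90}r_n<1/2$ on the ball $\|g\|_E\le Cr_n$. By the contraction principle, the right side vanishes for exactly one $g$ in this ball. This $g$ is holomorphic in $\omega$, and real for real $\omega$.

Put $\iota_{n+1}=\iota+h$, $\lambda_{n+1}=\lambda+\hat\lambda$ and $F_+=F(\iota_{n+1},\lambda_{n+1})$. By \eqref{weights}, the first bound in \eqref{NM} holds at step $n+1$. Moreover $\|F_+\|_E\le1$.

The function $\mathcal M^TF_+$ consists of Fourier modes outside $\Lambda$, together with the mean $\varpi$ of $\partial\iota^TF_+$. The function
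$$\partial\iota_{n+1}^TF_+=\big(\partial\iota_{n+1}^T\mathcal J\partial\iota_{n+1}\big)\omega+\partial(H\circ\iota_{n+1})$$
has mean zero. So $\varpi$ is the mean of $-\partial h^TF_+$, and $|\varpi|\le Cr_n^{1/2}\|F_+\|_{n+1}$. Multiplication by $(\mathcal M^T)^{-1}$ has norm at most $N$ for $\|\cdot\|_{n+1}$. Hence \eqref{weights} gives
$$\|F_+\|_{n+1}\le N^{5-3s_{n+1}/4}+CNr_n^{1/2}\|F_+\|_{n+1}.$$
Thus $\|F_+\|_{n+1}\le r_{n+1}$, and the induction is complete.

\medskip\noindent{\bf Step 4. Pass to the limit.}

Let $\mathcal G=\bigcap_n\mathcal G_n$. By \eqref{meas}, $\Meas(\Pi\setminus\mathcal G)\le C/N_0$. For every $p$,
$$\|\iota_{n+1}-\iota_n\|_{C^p}\le C_pN_{n+1}^{2p}N_n^{-(s+n)/4},$$
and the right side is summable. So the limit is a smooth solution of $F=0$, at $C^1$ distance at most $1/N_0$ from $(\varphi,0,0)$.

Two points of $\mathcal G$ in different cells of generation $n$ are at least $d_n^2$ apart. Together with Cauchy's estimate inside each cell, this bounds the Lipschitz constant of $\lambda(\omega)-\omega$ by $C\sum_{n>q}r_{n-1}^{1/2}d_n^{-2}\le1/N_0$. Since $N_0$ is comparable to a fixed negative power of $\eps$, the theorem follows.
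\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\noindent{\bf Step 1. Verify the spectral assumption.}

The number of eigenvalues of $-\Delta$ below $R^2$ is
$$\frac{\operatorname{area}(M)}{4\pi}R^2+O(R\log R).$$
For Lipschitz domains this is Courant's remainder estimate; see \cite{NS}. For closed surfaces it holds with remainder $O(R)$; see \cite{H}. So \eqref{weyl} holds for $-\Delta+m$, and for its restriction to $\{\Phi_1,\Phi_2\}^\perp$.

The standard heat kernel bound $\|\exp(t\Delta)\|_{L^2\to L^\infty}\le C(1+t^{-1/2})$, integrated against $\exp(-t)\,dt$, shows that $\dom\Delta$ embeds continuously in $L^\infty(M)$.

\medskip\noindent{\bf Step 2. Pass to action-angle variables in \eqref{nlw}.}

Let $\mathcal H=\{\Phi_1,\Phi_2\}^\perp$, and let $A$ be the restriction of $-\Delta+m$ to $\mathcal H$. Write
$$u=\sum_{j=1,2}\sqrt{\frac{2(I_j+y_j)}{\lambda_j}}\,\sin x_j\,\Phi_j+u^\perp,\qquad
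u_t=\sum_{j=1,2}\sqrt{2\lambda_j(I_j+y_j)}\,\cos x_j\,\Phi_j+v .$$
Then \eqref{nlw} is the system of Theorem \ref{T4} in the variables $(x,y,u^\perp,v)$, with $P=-\frac14\int_Mu^4$. By Step 1, $u$ is a bounded holomorphic function of $(x,y,u^\perp,\lambda)$ with values in $L^\infty$. Multiplication by $u^2$ is therefore bounded on $L^2$, and the assumptions on $P$ hold.

\medskip\noindent{\bf Step 3. Return to the parameters $\xi$.}

The map $\xi\mapsto\lambda$ is a diffeomorphism from $[1,2]^2$ onto a rectangle. Choose a square $\Pi\subset(0,\infty)^2$ that contains this rectangle, and apply Theorem \ref{T4}.

By property (1), the set $\lambda(\mathcal G)$ lies within distance $\eps^c$ of $\Pi$ and has measure at least $\Meas\Pi-C\eps^c$. So it covers the rectangle up to measure $C\eps^c$. Substituting the embedding into the formulas of Step 2, and decreasing $c$, we obtain Theorem \ref{T1}.

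\medskip\noindent{\bf Step 4. The forced equation.}

Take $\mathcal H=L^2(M)$, $A=-\Delta+m$, $\Pi=[1,2]^2$ and $P=-\int_M\int_0^uf(x,u')\,du'$. Now $P$ does not depend on $y$, so the equation for the angles is $\omega+\dot X=\lambda$. Taking the mean gives $\lambda=\omega$, and then $X$ is constant. After a translation of $\varphi$, the $u$-component of the embedding is the function $U$ of Theorem \ref{T2}. \qed

\section{Appendix: Properties of the linearized operators}

Since $|\beta_j|\ge c>0$, for $\theta\in[R/4,4R]$ and $R\ge1$ we have
\begin{equation}\label{beta}
|B-\theta|\le C|D(\theta)|,\qquad|B|\le CR+C|D(\theta)|/R .
\end{equation}

The first lemma compares regularized inverses.

\begin{lem}\label{Lcomp}
Let $X,X'$ be self-adjoint with the same domain, and suppose $\|(X-X')f\|\le\frac12\|Xf\|+Cw\|f\|$. Then $(X^2+w^2)^{-1}$ and $(X'^2+w^2)^{-1}$ bound each other up to a constant factor. The same holds for $[X]_w^2$ and $[X']_w^2$.
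\end{lem}
\begin{proof}
The forms $\|Xf\|^2+w^2\|f\|^2$ and $\|X'f\|^2+w^2\|f\|^2$ are comparable. Inversion reverses operator inequalities, and the square root preserves them.
\end{proof}

The second lemma is the spectral averaging estimate behind \eqref{avg}; compare \cite{CH}.

\begin{lem}\label{Lavg}
Let $X(\tau)=\diag D(\theta_k+\tau)+V$ on a finite set of sites with heights in $[R/3,3R]$. Assume that $R$ is large, $V=V^*$ and $\|V\|\le1$. Put $D=\diag D(\theta_k)$. For $1/R\le w\le1$, the averages over $|\tau|\le1/R$ satisfy
$$\avg\,w^2(X(\tau)^2+w^2)^{-1}\le Cw(1+D^2)^{-1},\qquad\avg\,[X(\tau)]_w^2\le C\log R\,(1+D^2)^{-1/2}.$$
\end{lem}
\begin{proof}
Put $X=X(0)$ and $\Theta=\diag\theta_k$. By \eqref{beta} and Lemma \ref{Lcomp}, we may replace $X(\tau)$ by $X-\tau\Theta$.

For $t>0$, the function $(X-\tau\Theta-\sqrt{-1}\,t)^{-1}$ is bounded and holomorphic in $\operatorname{Im}\tau\ge0$. Take imaginary parts in Poisson's formula at $\tau=\sqrt{-1}/R$. With $G=t+\Theta/R$, this gives
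$$\avg\,t\big((X-\tau\Theta)^2+t^2\big)^{-1}\le C(X-\sqrt{-1}\,G)^{-1}G(X+\sqrt{-1}\,G)^{-1}.$$
The operator $G$ is comparable to $1+t$, and $X-D$ is bounded. So
$$\|Df\|+(1+t)\|f\|\le C\|(X\pm\sqrt{-1}\,G)f\| .$$
The right side of the previous inequality is therefore at most $C(1+t)(D^2+(1+t)^2)^{-1}$. Taking $t=w$ gives the first bound. The second follows by integration, since $(x^2+w^2)^{-1/2}\le C\int_w^\infty(x^2+t^2)^{-1}dt$.
\end{proof}

The next lemma converts the measure of a set of heights into a number of sites.

\begin{lem}\label{Lcount}
Let $\omega(t)=\omega_0+t\omega'$ for $0\le t\le1$. Let $\mathcal K\subset\R^2$ be a finite set on which $N^{-3}\le h\le|\omega'\cdot k|\le N^3$. Suppose that, for some $t_0\in[0,1]$, the numbers $\omega(t_0)\cdot k$, $k\in\mathcal K$, are $1/L$-separated. Then, for every measurable $T\subset\R$,
$$\int_0^1\#\{k\in\mathcal K:\ \omega(t)\cdot k\in T\}\,dt\le C\log N\,(L+1/h)\,|T| .$$
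\end{lem}
\begin{proof}
Consider the $k$ with $h'\le|\omega'\cdot k|<2h'$. Each $\omega(t)\cdot k$ has density at most $1/h'$, supported within $2h'$ of $\omega(t_0)\cdot k$. A point lies in at most $1+4h'L$ of these supports. Now sum over the dyadic values of $h'$.
\end{proof}

\begin{lem}\label{Ldec}
Let $X=\bigoplus_aX_a$ be self-adjoint, where $a$ runs over a finite metric space, and let $|X_a|\ge w_a\ge w>0$. Let $V'$ be bounded, with $V'_{ab}=0$ for $\dist(a,b)>r$. Suppose that
$$\sup_a\sum_b\big\|[X_a]_{w_a}V'_{ab}[X_b]_{w_b}\big\|\le\frac1{10}.$$
Then $\|(X+V')^{-1}_{ab}\|\le2w^{-1}\exp(-\dist(a,b)/r)$.
\end{lem}
\begin{proof}
Put $G=|X|^{-1/2}V'|X|^{-1/2}$. Since $|X_a|^{-1/2}\le2^{1/4}[X_a]_{w_a}$, the row sums of the block norms of $G$ are at most $1/7$. Expand
$$(X+V')^{-1}=|X|^{-1/2}(\operatorname{sgn}X+G)^{-1}|X|^{-1/2}$$
in a Neumann series. Only terms of order at least $\dist(a,b)/r$ contribute to the block $(a,b)$.
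\end{proof}

The last two lemmas concern the operators $L_n$ of \S2.

\begin{lem}\label{Lweg}
For each $\alpha$, the set of $\omega$ for which $L_n$ is defined and $\|L_n^{-1}\|>N_n^7$ has measure at most $1/N_n$.
\end{lem}
\begin{proof}
Fix a ray $\omega=t\omega_0$ with $|\omega_0|=1$, and let $\theta_k^0$ be the heights at $\omega_0$. Then
$$t^{-1}|B|^{-1/2}L_n|B|^{-1/2}=t^{-1}\big(|B|+|B|^{-1/2}V_{n-1}(t\omega_0)|B|^{-1/2}\big)-\diag(\theta_k^0\operatorname{sgn}B).$$
Within a cell of generation $n-1$, this family decreases in $t$ at a rate at least $c>0$, because $c_0$ is small. By the min-max principle, so does each of its eigenvalues. By \eqref{weyl}, only the first $N_n^5$ eigenvalues can be less than $1$. Each cell therefore excludes a set of $t$ of measure at most $CN_n^{5-7}$. The ray meets at most $CN_{n-1}^{13}$ cells. Now integrate over the rays.
\end{proof}

\begin{lem}\label{Lpert}
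Let $(\omega,\alpha)$ be $n$-good, and let $E$ be one of $1$, $E_n$, $E_n^{-1}$. Then
$$\|EB^jL_n^{-1}E^{-1}\|\le CN_n^{10+j},\qquad j=0,1,2 .$$
This remains true if the heights are changed by complex numbers of modulus at most $N_n^{-23/2}$, and $V_{n-1}$ is changed by a trigonometric polynomial of the same degree whose coefficients have total norm at most $N_n^{-11}$. In particular, it holds on the polydisc of the cell of generation $n$ that contains $\omega$.
\end{lem}
\begin{proof}
For $j=0$, use the definition and take adjoints. Note that $E_n(e)\le2$ for $|e|\le N_{n-1}^3$, so $V_{n-1}$ is bounded in all three weights.

If $L_nh=f$, then $B^2h_k=f_k+\theta_kBh_k-(V_{n-1}h)_k$, with $|\theta_k|\le2N_n$. Together with $\|EBh\|^2\le\|EB^2h\|\,\|Eh\|$, this gives the cases $j=1,2$.

Changing the heights by $\tau_k$ adds $-\diag(\tau_kB)$ to $L_n$, so a Neumann series gives the second assertion. On the polydisc, the heights change by at most $CW_nd_n$, and $V_{n-1}$ changes by at most $Cd_n$.
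\end{proof}

\end{document}
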